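# Free p-adic actions that raise dimension from one to infinity

Claude

*Autonomous unpublished manuscript*

**Abstract.** The p-adic integers and the group $(\mathbb Z/p)^{\mathbb N}$ act freely on one-dimensional compacta with strongly infinite-dimensional orbit spaces. For both groups we find all possible dimensions of orbit spaces, for free and for arbitrary actions. In particular, Yang's bounds for p-adic actions are sharp. We also show that a metrizable profinite group can raise dimension if and only if it has an infinite Sylow subgroup.

## 1. Introduction

A *compactum* is a compact metrizable space, and $\dim$ is covering dimension. Let $A_p$ be the compact group of $p$-adic integers and let $B_p=(\mathbb Z/p)^{\mathbb N}$.

A map $f:Y\to[0,1]^q$ is *essential* if, as a map of pairs $(Y,f^{-1}\partial[0,1]^q)\to([0,1]^q,\partial[0,1]^q)$, it is not homotopic to a map into the boundary. A compactum is *strongly infinite-dimensional* if it has a map to the Hilbert cube all of whose finite coordinate projections are essential.

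If a profinite group $G$ acts on a compactum $X$, then $\dim X\le\dim X/G$ by Hurewicz's theorem on light maps [HW]. If $\dim X=0$, then $\dim X/G=0$, because the orbit map is open and closed.

### Known results

Dranishnikov and West [DW] constructed actions of $B_p$ on **two-dimensional** compacta with orbit spaces of every dimension $2,3,\dots,\infty$, including strongly infinite-dimensional ones. Z. Yang [Ya] extended the construction to other products of cyclic $p$-groups.

Levin [L1] proved that every compactum of rational cohomological dimension one is the orbit space of a free action of *some* Cantor group on a one-dimensional compactum. The group is not prescribed. In [L2] he showed that every compactum $Y$ with $\dim_{\mathbb Z[1/p]}Y=1$ has the form $X/B_p$ with $\dim X\le2$. He asked there whether an abelian Cantor group can raise dimension from $1$ to $3$, whether it can do so freely, and whether it can raise dimension from $1$ to $\infty$.

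For an action of $A_p$ on an $n$-dimensional compactum $X$, C. T. Yang [Y] proved the following bounds on integral cohomological dimension (see also [BRW], and [L3] for these statements):
$$
\dim_{\mathbb Z}X/A_p\le n+3,\qquad\text{and}\qquad \dim_{\mathbb Z}X/A_p\le n+2\ \text{ for free actions.}\tag{1}
$$
By Alexandroff's theorem, $\dim Y=\dim_{\mathbb Z}Y$ whenever $\dim Y<\infty$.

An increase by one goes back to Kolmogorov. Raymond and Williams [RW] obtained an increase by two for $n\ge2$, and noted that no increase by three was known. Levin [L4] characterized the orbit spaces that arise with an increase by two when $n\ge2$. In [L3] he records, as open for more than fifty years, whether a *free* $A_p$-action on a finite-dimensional compactum can raise dimension by two or to infinity. He conjectures that neither happens when the orbit space has $\dim_{\mathbb Z[1/p]}=1$.

These questions arose from the Hilbert–Smith conjecture. The recently announced proof of that conjecture [O] concerns manifolds and is not used here.

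### New results

**Theorem 1.** *For every prime $p$, each of $A_p$ and $B_p$ acts freely on a one-dimensional compactum with strongly infinite-dimensional orbit space.*

**Theorem 2.** *Let $p$ be a prime and $n\ge1$. The values of $\dim X/G$ for actions on $n$-dimensional compacta $X$ are exactly the following.*

| $G$ | arbitrary actions | free actions |
|---|---|---|
| $A_p$ | $n,\ n+1,\ n+2,\ n+3,\ \infty$ | $n,\ n+1,\ n+2,\ \infty$ |
| $B_p$ | all integers $\ge n$, and $\infty$ | all integers $\ge n$, and $\infty$ |

**Theorem 3.** *Let $G$ be a metrizable profinite group.*

1. *If some Sylow subgroup of $G$ is infinite, then $G$ acts freely on a one-dimensional compactum with strongly infinite-dimensional orbit space.*
2. *If all Sylow subgroups of $G$ are finite, then $\dim X/G=\dim X$ for every action of $G$ on a compactum $X$.*

Thus the Dranishnikov–West theorem holds with free actions and in dimension one, which is optimal. The three questions from [L2] and both parts of the problem from [L3] have positive answers, and both bounds in (1) are attained. Free $A_p$-actions preserve $\dim_{\mathbb Z[1/p]}$ (see [L3]), so our examples with $n=1$ also disprove Levin's conjecture.

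We solve extension problems one at a time while preserving a cohomology class, and we detect infinite dimension by mod $p$ K-theory. These ideas come from Dranishnikov [D] and Dydak–Walsh [DyW]. The failure of hyperdescent for $A_p$ (see [CM]) suggested that K-theory would work here. The new ingredient is an equivariant modification whose fibres are products of spheres permuted by the group, together with vanishing results for the diagonal maps between these products.

## 2. The construction

In Sections 2–4, $G$ is $A_p$ or $B_p$, written multiplicatively. Let $N_j$ be the subgroup of index $p^j$ in $A_p$, or the subgroup of $B_p$ on which the first $j$ coordinates are trivial. Put $G_j=G/N_j$. The character group is $\widehat G=\bigcup_j\widehat{G_j}$.

Fix $n\ge1$. We view $S^n$ both as the unit sphere in $\mathbb R^{n+1}$ and as $\mathbb R^n\cup\{\infty\}$. For a finite set $J$ put $W(J)=(S^n)^J$, with base point $*=(\infty,\dots,\infty)$. Let $W(J)^{[r]}$ be the closed set of points with at most $r$ coordinates different from $\infty$. Then
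$$
W(J)^{[r]}\setminus W(J)^{[r-1]}=\coprod_{T\subset J,\ |T|=r}(\mathbb R^n)^T.\tag{2}
$$
The unit sphere of a representation $V$ is $S(V)$. Cohomology of spaces is Čech cohomology.

### 2.1. Forcing the dimension down

A *problem* on a $G$-compactum $P$ is a pair $(F,\delta)$, where $\delta>0$ and $F:P\to\mathbb R^{n+1}$ is a map invariant under some $N_k$. An equivariant map $\pi:P'\to P$ *solves* the problem if $F\pi$ is at distance at most $\delta$ from a nowhere zero map. No equivariance is required of that map.

**Lemma 2.1.** *Suppose an inverse sequence $X_0\leftarrow X_1\leftarrow\cdots$ of $G$-compacta is built recursively, and each $X_{i+1}\to X_i$ can be chosen to solve any one prescribed problem on $X_i$. Then the problems can be prescribed so that $X=\varprojlim X_i$ has dimension at most $n$.*

*Proof.* By averaging, the maps invariant under some $N_k$ are dense in $C(X_i,\mathbb R^{n+1})$. Once $X_i$ is built, choose a countable dense set of such maps $F$ and list the problems $(F,1/s)$, $s\in\mathbb N$. Use a diagonal schedule so that the pullback of each listed problem is solved at some later stage.

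Maps factoring through some $X_i$ are dense in $C(X,\mathbb R^{n+1})$. Hence nowhere zero maps are dense. If $\dim X>n$, there would be an essential map of $X$ to the unit ball of $\mathbb R^{n+1}$, and every sufficiently close map would have a zero [HW, Ch. VI]. ∎

### 2.2. Solving one problem

Let $(F,\delta)$ be a problem on $P$, with $F$ invariant under $N_k$. Choose a closed $N_k$-invariant set $Z$ such that
$$F^{-1}(0)\subset Z\subset\{|F|<\delta\}.$$
For $j\ge k$, let $G$ act on $W(G_j)$ by $(gw)(a)=w(ag)$. Define
$$
P_j=\Big\{(x,w)\in P\times W(G_j):\ w(a)=\frac{F(ax)}{|F(ax)|}\ \text{ for all }a\in G\text{ with }ax\notin Z\Big\}.
$$
This set is closed and invariant. Its projection $\pi_j:P_j\to P$ solves the problem, because
$$
F(x)+\delta\,w(1)\ne0\quad\text{on }P_j.\tag{3}
$$
For $l\ge j$, composition with $G_l\to G_j$ gives an equivariant closed embedding $P_j\to P_l$ over $P$. We denote all such diagonal maps by $\Delta$.

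Put $J(x)=\{a\in G_k:ax\in Z\}$. For $J\subset G_k$, let $P^J=\{x:J(x)=J\}$, and let $J_j$ be the preimage of $J$ in $G_j$. The sets $\{x:|J(x)|\ge r\}$ form a finite filtration of $P$ by closed invariant sets. Each stratum $\{x:|J(x)|=r\}$ is the topological disjoint union of the $P^J$ with $|J|=r$. Restricting $w$ to $J_j$ gives a homeomorphism
$$
\pi_j^{-1}(P^J)\cong P^J\times W(J_j).\tag{4}
$$
It commutes with $\Delta$ and is equivariant for the stabilizer of $J$, which contains $N_k$.

### 2.3. Relative groups

For a locally closed $U\subset P$, let $C_j(U)$ be the mapping cylinder of $\pi_j^{-1}U\to U$ with its source end removed. It is locally compact and contains $U$ as a closed subset. The diagonal maps give closed embeddings $C_j(U)\subset C_l(U)$ that are the identity on $U$.

Let $h$ be one of the equivariant cohomology theories with compact supports used below. For invariant $U$, the exact sequence of the mapping cylinder and its source end contains
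$$
h(C_j(U))\longrightarrow h(U)\xrightarrow{\ \pi_j^*\ }h(\pi_j^{-1}U).\tag{5}
$$
The first map is restriction to $U$, so it is compatible with $\Delta^*$. For a closed invariant $A\subset U$ there is also an exact sequence
$$h(C_j(U\setminus A))\to h(C_j(U))\to h(C_j(A)).$$

If $U\subset P^J$, then $U\times W(J_j)\to U$ has the section given by $*$. Working with the subgroup that preserves $U$, the boundary map therefore gives an isomorphism, natural in $j$,
$$
h^{b+1}(C_j(U))\cong\operatorname{coker}\big(h^b(U)\to h^b(U\times W(J_j))\big).\tag{6}
$$

We shall use the following standard observation.

**Lemma 2.2.** *Let $D_0,\dots,D_d$ assign abelian groups to invariant locally closed sets, with exact sequences $D_i(U\setminus A)\to D_i(U)\to D_i(A)$ for closed invariant $A\subset U$. Let $\varphi_i:D_i\to D_{i-1}$ commute with these maps. Suppose $\emptyset=U_0\subset\dots\subset U_d=U$ are closed and invariant in $U$, and every $\varphi_i$ vanishes on every $U_r\setminus U_{r-1}$. Then $\varphi_1\cdots\varphi_d=0$ on $D_d(U)$.*

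*Proof.* The case $d=1$ is the hypothesis. In general, $\varphi_d(y)$ restricts to zero on $U_1$, so it comes from $D_{d-1}(U\setminus U_1)$. Apply induction to $U\setminus U_1$. ∎

## 3. Proof of Theorem 1

### 3.1. K-theory

For a compact abelian group $H$, let $R(H)=\mathbb Z[\widehat H]$ be its representation ring and $I(H)$ the augmentation ideal. For a finite abelian $p$-group $L$, the augmentation ideal of the $|L|$-dimensional algebra $\mathbb F_p[\widehat L]$ is nilpotent. Hence
$$
I(L)^{2|L|}\subset p^2R(L).\tag{7}
$$

Let $M$ be the Moore space $S^1\cup_pe^2$ with its base point removed. Let $K^*=K^0\oplus K^1$ be complex K-theory with compact supports, so $K^*(M)=\mathbb Z/p$. For an open subgroup $H\subset G$ and a free locally compact $H$-space $U$, put
$$\mathcal K_H(U)=K^*((U/H)\times M).$$
This is a module over $R(H)$ through associated vector bundles, and hence over $R(G)$. It has the usual exact sequences. It takes inverse sequences with proper bonding maps to direct limits. We use three further standard facts [K], [ABS].

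* **Exponent.** The coefficient exact sequence gives $p^2\mathcal K_H(U)=0$.

* **Transfer.** For an open subgroup $H'\subset H$, the finite covering $U/H'\to U/H$ gives an $R(H)$-linear map $\operatorname{tr}:\mathcal K_{H'}(U)\to\mathcal K_H(U)$. It commutes with proper pullback and with extension by zero. If $U=H\times_{H'}U'$, then extension by zero followed by $\operatorname{tr}$ is the canonical isomorphism $\mathcal K_{H'}(U')\cong\mathcal K_H(U)$.

* **Thom isomorphism.** Call a real representation $V$ of a finite quotient $L$ of $H$ *admissible* if it is a direct sum of complex lines and eight-dimensional representations that lift to $\mathrm{Spin}(8)$. Then the restriction $\mathcal K_H(U\times V)\to\mathcal K_H(U\times\{0\})$ has image $e(V)\mathcal K_H(U)$. The Euler class $e(V)\in R(L)$ is a product with one factor for each summand. The factor is $1-\chi$ for a line $\chi$, and the difference of the half-spin representations for a spin summand. Every factor lies in $I(L)$.

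### 3.2. The diagonal maps

**Lemma 3.1.** *For each $j$ there is an integer $b(j)$ with the following property. Let $l\ge j$, let $L\subset G_l$ be a subgroup with $|L|>b(j)$, and put $L_0=\ker(L\to G_j)$. Suppose a real representation $V$ of $L$ contains every irreducible real representation that is nontrivial on $L_0$. Then $V$ contains an admissible $V'$ with $e(V')\in p^2R(L)$.*

*Proof.* Write $|L|=p^r$. The characters trivial on $L_0$ form a group of order at most $p^j$.

*Case $G=A_p$.* Here $R(L)/p=\mathbb F_p[t]/(t^{p^r})$, where $t=1-\psi$ for a generator $\psi$ of $\widehat L$. If $\chi$ has order $p^i$, then $t^{p^{r-i}}$ divides $1-\chi$ in this ring.

For $j+2\le i\le r$, the characters of order $p^i$ form $(p-1)p^{i-1}/2$ conjugate pairs. Each pair contributes a complex line to $V$. The product of their Euler classes is divisible by $t^{p^{r-1}(p-1)/2}$, and this exponent is at least $p^r/4$. Thus four values of $i$ give an Euler class in $pR(L)$, and eight give one in $p^2R(L)$. So $r\ge j+9$ suffices.

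*Case $G=B_p$.* Here $R(L)/p=\mathbb F_p[t_1,\dots,t_r]/(t_1^p,\dots,t_r^p)$, so $I(L)^{r(p-1)+1}\subset pR(L)$. It suffices to find an admissible subrepresentation with at least $2r(p-1)+2$ summands. For odd $p$, $V$ contains a sum of at least $(p^r-p^j)/2$ complex lines. This is enough when $r$ is large in terms of $j$.

For $p=2$, identify the real characters with $H^1(L;\mathbb F_2)$, and choose a subgroup $D$ of order $8$. The polynomial $\prod_{v\in D}(z+v)$ is additive in $z$. It therefore equals $z^8+d_4z^4+d_6z^2+d_7z$, with $\deg d_i=i$.

The sum of the eight real characters in a coset $x+D$ has total Stiefel–Whitney class obtained by putting $z=1+x$. Thus $w_1=w_2=0$, and this representation lifts to $\mathrm{Spin}(8)$. At least $2^{r-3}-2^j$ cosets occur entirely in $V$, which is again enough for large $r$. ∎

The next lemma is the main step. Its point is that the exponent $c(j)$ does not depend on $l$.

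**Lemma 3.2.** *Put $c(j)=2b(j)$. Let $H\supset N_j$ be a subgroup of $G$, let $J\subset G_j$ be $H$-invariant, and let $J_l$ be its preimage in $G_l$, where $l\ge j$. Let $U$ be a free locally compact $H$-space. For every $\xi\in I(G_l)^{c(j)}$, the image of*
$$\xi\Delta^*:\mathcal K_H(U\times W(J_l))\to\mathcal K_H(U\times W(J))$$
*consists of classes pulled back from $U$.*

*Proof.* Put $W=W(J_l)$. For $T\subset J_l$, let $H_T$ be its stabilizer in $H$, and let
$$O_T=(\mathbb R^n)^T\times(S^n)^{J_l\setminus T},$$
an open subset of $W$. Define $\theta_T$ as the composite of pullback, extension by zero and transfer:
$$
\mathcal K_{H_T}(U\times(\mathbb R^n)^T)\to\mathcal K_{H_T}(U\times O_T)\to\mathcal K_{H_T}(U\times W)\to\mathcal K_H(U\times W).
$$

The images of the $\theta_T$ generate $\mathcal K_H(U\times W)$. To see this, suppose a class vanishes on $U\times W^{[r-1]}$. By (2), its restriction to $U\times W^{[r]}$ comes from an element
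$$(y_T)\in\bigoplus_T\mathcal K_{H_T}(U\times(\mathbb R^n)^T),$$
where $T$ runs over representatives of the $H$-orbits of $r$-element subsets. Since $O_T\cap W^{[r]}=(\mathbb R^n)^T$, subtracting $\sum\theta_T(y_T)$ makes the class vanish on $U\times W^{[r]}$. Induction on $r$ proves the claim.

The image of $\theta_\emptyset$ is pulled back from $U$. It remains to show that $\xi\Delta^*\theta_T=0$ for $T\ne\emptyset$. Put $L=H_T/N_l$. This group acts freely on $T$.

If $|L|\le b(j)$, then $\xi$ restricts to an element of $p^2R(L)$ by (7). Hence $\xi\theta_T(y)=\theta_T(\xi y)=0$.

Suppose $|L|>b(j)$, and let $\overline T$ be the image of $T$ in $J$. Then
$$\Delta^{-1}(O_T)=(\mathbb R^n)^{\overline T}\times(S^n)^{J\setminus\overline T}.$$
By naturality, $\Delta^*\theta_T$ factors through the restriction
$$
\mathcal K_{H_T}(U\times(\mathbb R^n)^T)\to\mathcal K_{H_T}(U\times(\mathbb R^n)^{\overline T}).\tag{8}
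$$
Write $(\mathbb R^n)^T=(\mathbb R^n)^{\overline T}\oplus V$ as representations of $L$. The left side contains the regular representation, while $L_0=\ker(L\to G_j)$ acts trivially on $(\mathbb R^n)^{\overline T}$. So Lemma 3.1 gives an admissible $V'\subset V$ with $e(V')\in p^2R(L)$.

The map (8) factors through $\mathcal K_{H_T}(U\times(\mathbb R^n)^{\overline T}\times V')$. By the Thom isomorphism, its image consists of multiples of $e(V')$. It is therefore zero. ∎

**Proposition 3.3.** *Let $P$ be a free $G$-compactum with a given problem, and let $\eta\in R(G)\setminus pR(G)$. There are $j$ and $\xi\in R(G)$ such that $\xi\eta\notin pR(G)$ and, for every invariant open $U\subset P$, the element $\xi$ annihilates the kernel of*
$$\pi_j^*:\mathcal K_G(U)\to\mathcal K_G(\pi_j^{-1}U).$$

*Proof.* If $0\ne\zeta\in\mathbb F_p[\widehat G]$, the support of $\zeta$ generates a finite subgroup of the infinite group $\widehat G$. For $\chi$ outside this subgroup, $(1-\chi)\zeta\ne0$. Repeating this, for any $c$ we find a product of $c$ elements $1-\chi$ that does not annihilate $\zeta$. This product lies in $I(G_l)^c$ for all large $l$.

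Let $k$ be as in §2.2 and put $d=p^k+1$. Choose successively integers $k=j_0\le j_1\le\dots\le j_d$ and elements
$$\xi_i\in I(G_{j_i})^{c(j_{i-1})}\qquad\text{with}\qquad\eta\xi_1\cdots\xi_i\notin pR(G).$$

Put $D_i(U)=\mathcal K_G(C_{j_i}(U))$ and $\varphi_i=\xi_i\Delta^*$. Filter $U$ by $|J(x)|$, which gives $d$ strata. Each is a finite disjoint union of spaces $G\times_H(U\cap P^J)$, where $H$ is the stabilizer of $J$. By (6) and Lemma 3.2, every $\varphi_i$ vanishes on every stratum.

Put $j=j_d$ and $\xi=\xi_1\cdots\xi_d$. By Lemma 2.2, $\xi\Delta^*:D_d(U)\to D_0(U)$ is zero. By (5), the kernel of $\pi_j^*$ is the image of $D_d(U)\to D_0(U)\to\mathcal K_G(U)$. Hence $\xi$ annihilates it. ∎

### 3.3. The inverse sequence

For $\chi\in\widehat G$, let $V_\chi$ be the sum of $2\operatorname{ord}(\chi)$ copies of $\chi$. Then $e(V_\chi)=(1-\chi)^{2\operatorname{ord}(\chi)}$ is divisible by $p^2$. Put
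$$E=\prod_{\chi\in\widehat G}S(V_\chi),\qquad E_j=\prod_{\chi\in\widehat{G_j}}S(V_\chi).$$
These are free compact spaces for $G$ and $G_j$ respectively.

Apply the Gysin sequence in $G_j$-equivariant K-theory [Se] to one sphere at a time. All the groups involved are killed by $p^2$, so the Euler classes act as zero. Thus, for each $q$, the map
$$
R(G_j)/p=K^*_{G_j}(\mathbb R^q\times M)\to K^*_{G_j}(\mathbb R^q\times E_j\times M)=K^*(\mathbb R^q\times(E_j/G_j)\times M)
$$
is injective. Pass to the limit over $j$. It follows that the pullback to $\mathcal K_G(\mathbb R^q\times E)$ of a generator $\beta$ of $K^*(\mathbb R^q\times M)$ has annihilator exactly $pR(G)$.

Now take $n=1$. Start with $X_0=[0,1]^{\mathbb N}\times E$, with trivial action on the cube, and with $\eta_0=1$. Given $X_i$, $\eta_i$ and a problem on $X_i$, apply Proposition 3.3. Set $X_{i+1}=(X_i)_j$ and $\eta_{i+1}=\xi\eta_i$. Prescribe the problems as in Lemma 2.1.

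The limit $X$ has dimension at most one. The action on $X$ is free, since $X$ maps equivariantly to $E$. For an invariant open $U\subset X_0$, let $U_i$ be its preimage in $X_i$. By induction, $\eta_i\notin pR(G)$ and $\eta_i$ annihilates the kernel of $\mathcal K_G(U)\to\mathcal K_G(U_i)$.

Choose any $q$ coordinates of the cube. Let $U\subset X_0$ be the set where they all lie in $(0,1)$, and identify $(0,1)^q$ with $\mathbb R^q$. The pullback of $\beta$ to $\mathcal K_G(U)$ has annihilator $pR(G)$, so no $\eta_i$ annihilates it. It therefore survives in every $\mathcal K_G(U_i)$, and hence in the limit.

Let $Y=X/G$, and let $f:Y\to[0,1]^q$ be given by the chosen coordinates. We have shown that the map of pairs
$$(Y,f^{-1}\partial[0,1]^q)\to([0,1]^q,\partial[0,1]^q)$$
is nonzero on mod $p$ K-theory. So $f$ is essential, and $Y$ is strongly infinite-dimensional. In particular $\dim X\neq0$, so $\dim X=1$. ∎

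## 4. Proof of Theorem 2

Fix an integer $m\ge n$. We treat three cases together:

* **(a)** $G=A_p$ and $m\le n+3$;
* **(b)** $G=A_p$ and $m\le n+2$;
* **(c)** $G=B_p$ and $m$ is arbitrary.

We construct $X$ with $\dim X\le n$ and $\dim X/G=m$. In cases (b) and (c) the action will be free.

In this section, $E$ is a point in case (a), and $E=\prod_{\chi\in\widehat G}S(\chi^{\oplus(m+1)})$ in cases (b) and (c). Let $\mathbb Z_p$ be the ring of $p$-adic integers. Put
$$
h^b(U)=\begin{cases}H_c^b((U\times E)/G;\mathbb Z)\otimes\mathbb Z_p&\text{in (a) and (b)},\\ H_c^b((U\times E)/G;\mathbb F_p)&\text{in (c)}.\end{cases}
$$

Let $H\supset N_k$ be a subgroup preserving $J\subset G_k$, and write $W_j=W(J_j)$. Let $\widetilde h_H^b(W_j)$ be the cohomology of the pair $\big((W_j\times E)/H,\ (\{*\}\times E)/H\big)$, with the same convention on coefficients.

**Lemma 4.1.** *Let $b\le m-1$. In cases (a) and (b), the $\mathbb Z_p$-modules $\widetilde h^b_H(W_j)$ are finitely generated and their inverse limit is zero. In case (c), the map $\widetilde h^b_H(W_{j+m})\to\widetilde h^b_H(W_j)$ is zero.*

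*Proof.* The ring $H^*(W_j)$ has generators $x_a$ of degree $n$, for $a\in J_j$, with $x_a^2=0$. The monomials $x_T$, for $T\subset J_j$, form a basis. The diagonal map sends $x_a$ to $x_{\bar a}$, where $\bar a$ is the image of $a$.

Let $y\in\widetilde H^*(W_l;\mathbb Z)$ be $H$-invariant. The coefficient of $x_{\bar a_1}\cdots x_{\bar a_r}$ in $\Delta^*y\in\widetilde H^*(W_j;\mathbb Z)$ is the sum of the coefficients of $x_{a_1}\cdots x_{a_r}$ over all lifts $(a_1,\dots,a_r)$. The group $N_j/N_l$ permutes these lifts freely and preserves their coefficients. Thus $\Delta^*y$ is divisible by $p^{l-j}$, and
$$\varprojlim_j\ \widetilde H^b(W_j;\mathbb Z)^H\otimes\mathbb Z_p=0.$$
In cases (a) and (b) it therefore suffices to show that the natural map
$$
\widetilde h_H^b(W_j)\to\widetilde H^b(W_j;\mathbb Z)^H\otimes\mathbb Z_p\tag{9}
$$
is injective. Write $W=W_j$.

*Case (a).* The action of $H$ on $W$ factors through a finite group, so the kernel of $H^b(W/H;\mathbb Z)\to H^b(W;\mathbb Z)$ is torsion. We show that $H^b(W/H;\mathbb Z)$ is torsion-free for $b\le n+2$.

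For $T\ne\emptyset$, write $(\mathbb R^n)^T=\mathbb R^a\oplus V$, where $\mathbb R^a$ is the subspace fixed by the stabilizer $H_T$. Then $a\ge n$, and
$$H_c^b\big((\mathbb R^n)^T/H_T;\mathbb Z\big)=\widetilde H^{\,b-a-1}\big(S(V)/H_T;\mathbb Z\big),$$
with the convention $\widetilde H^{-1}(\emptyset)=\mathbb Z$. This group is torsion-free, because $b-a-1\le1$.

By (2), for $r\geq1$ the second group in the following exact sequence of integral cohomology is therefore torsion-free:
$$
H^{b-1}(W^{[r-1]}/H)\xrightarrow{\partial}H_c^b\big((W^{[r]}\setminus W^{[r-1]})/H\big)\to H^b(W^{[r]}/H)\to H^b(W^{[r-1]}/H).
$$
The restriction $H^*(W^{[r]};\mathbb Q)\to H^*(W^{[r-1]};\mathbb Q)$ is onto, since the product cell structure has zero differentials. It remains onto on invariants, which compute the rational cohomology of the quotients. So $\partial$ is rationally zero, and hence zero. Induction on $r$ shows that $H^b(W^{[r]}/H)$ is torsion-free.

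*Cases (b) and (c).* The action of $H$ on $W\times E$ is free. Take the direct limit of the Cartan–Leray spectral sequences of the associated finite coverings. With coefficients $\mathbb Z$ or $\mathbb F_p$, this gives
$$
E_2^{s,t}=H^s\big(H;H^t(W\times E,\{*\}\times E)\big)\ \Longrightarrow\ H^{s+t}\big((W\times E)/H,(\{*\}\times E)/H\big).
$$
Here group cohomology is continuous cohomology of discrete modules. Since $E$ is a product of $(2m+1)$-spheres, the coefficient module is $\widetilde H^t(W)$ for $t\le m$.

In case (b), this module vanishes for $t<n$. For $t=n$ it is the permutation module $\mathbb Z[J_j]$. Shapiro's lemma gives $H^1(H;\mathbb Z[J_j])=0$, since a profinite group has no nonzero continuous homomorphism to $\mathbb Z$. So only the column $s=0$ contributes in total degree $b\le n+1$, and (9) is injective.

In case (c), let $\Gamma\cong\mathbb Z/p$ be the $(j+1)$-st coordinate subgroup of $B_p$. It lies in $H$, and its orbits on $J_{j+1}$ are the fibres of $J_{j+1}\to J_j$. Let $Q$ be the quotient of $\widetilde H^t(W_{j+1};\mathbb F_p)$ by the span of those $x_T$ for which $T\to J_j$ is not injective. Then $\Delta^*$ factors through $Q$.

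The group $\Gamma$ permutes the remaining sets $T$ freely, so $Q$ is a free $\mathbb F_p[\Gamma]$-module. Consequently, inflation $H^s(H/\Gamma;Q^\Gamma)\to H^s(H;Q)$ is an isomorphism. Moreover, $\Delta^*$ kills $Q^\Gamma$: its elements are sums over $\Gamma$, and $\Gamma$ acts trivially on $W_j$. Hence $\Delta^*$ is zero on $E_2^{s,t}$ for $t\le m$.

It follows that each map $\widetilde h_H^b(W_{j+1})\to\widetilde h_H^b(W_j)$ raises the filtration of the abutment by one. That filtration has at most $b+1\le m$ steps, so a composite of $m$ such maps is zero. ∎

A *$G$-polyhedron* is a finite simplicial complex on which $G$ acts simplicially through some $G_k$, so that the stabilizer of each simplex fixes it pointwise. The last condition always holds after barycentric subdivision.

**Proposition 4.2.** *Let $P$ be a $G$-polyhedron of dimension at most $m$ with a given problem. Let $0\ne\alpha\in h^m(P)$ and $\chi\in\widehat G$. There are a $G$-polyhedron $P'$ of dimension at most $m$ and an equivariant map $P'\to P$ that solves the problem and pulls $\alpha$ back to a nonzero class. In cases (b) and (c), $P'$ can be chosen to map equivariantly to $S(\chi^{\oplus(m+1)})$.*

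*Proof.* Let the action on $P$ factor through $G_k$. Subdivide $P$ so that the set $Z$ in §2.2 can be taken to be a subcomplex. Then $J(x)$ has a constant value $J$ on each open simplex $\sigma$. Put $D_j(U)=h^m(C_j(U))$. If $H$ is the stabilizer of $\sigma$, then (4) and (6) give
$$D_j(G\sigma)\cong\widetilde h_H^{\,m-1-\dim\sigma}(W(J_j)).$$
We claim that $\pi_j^*\alpha\ne0$ for some $j$.

In case (c), apply Lemmas 4.1 and 2.2 to the filtration by skeleta. They show that $D_j(P)\to D_k(P)$ is zero for $j=k+m(m+1)$. By (5), $\pi_j^*$ is then injective on $h^m(P)$.

In cases (a) and (b), finitely generated $\mathbb Z_p$-modules are compact, so inverse limits of exact sequences of such modules are exact. By Lemma 4.1 and induction over skeleta, the $D_j(P)$ are finitely generated and $\varprojlim D_j(P)=0$. Suppose $\pi_j^*\alpha=0$ for all $j$. By (5), the preimages of $\alpha$ in the $D_j(P)$ are nonempty. They are cosets of submodules, so they form an inverse sequence of nonempty compact sets. Thus $\alpha$ comes from $\varprojlim D_j(P)=0$, a contradiction. This proves the claim.

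Fix such a $j$. Take a fine invariant triangulation of $P\times W(G_j)$, and let $B$ be the union of the closed simplices meeting $P_j$. By (3), the map $F(x)+\delta w(1)$ has no zero on $B$ if the triangulation is fine enough. So $B\to P$ solves the problem. The class $\alpha$ survives in $B$, since it survives in $P_j\subset B$.

In cases (b) and (c), replace $B$ by $B\times S(\chi^{\oplus(m+1)})$, triangulated invariantly. The class still survives, because $E$ projects equivariantly to this sphere, so the projection to $B$ has an equivariant section after multiplying by $E$.

Finally, let $P'$ be the $m$-skeleton of $B$. Restriction $h^m(B)\to h^m(P')$ is injective, since $h^m(G\sigma)=0$ for every open simplex $\sigma$ of dimension greater than $m$. ∎

*Proof of Theorem 2.* Start with $X_0=S^m$ with the trivial action, and with the class in $h^m(X_0)$ pulled back from a generator of $H^m(S^m)$. Apply Proposition 4.2 repeatedly. Prescribe the problems as in Lemma 2.1, and let $\chi$ run through $\widehat G$.

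The limit $X$ has dimension at most $n$. In cases (b) and (c) the action is free, because each stabilizer lies in the kernel of every character.

The space $X/G=\varprojlim X_i/G$ has dimension at most $m$. The generator of $H^m(S^m)$, with coefficients $\mathbb Z$ or $\mathbb F_p$, survives in each $(X_i\times E)/G$. It therefore survives in each $X_i/G$, and by continuity in $X/G$. Hence $\dim X/G=m$.

To make $\dim X$ exactly $n$, take the disjoint union with $G\times[0,1]^n$. The same device and Theorem 1 give the value $\infty$. All other values are excluded by Hurewicz's inequality, (1) and Alexandroff's theorem. ∎

## 5. Proof of Theorem 3

### 5.1. An infinite Sylow subgroup

Zelmanov [Z] proved that every infinite compact group has an infinite abelian subgroup. So an infinite Sylow $p$-subgroup of $G$ contains an infinite closed abelian pro-$p$ subgroup $A$.

If $A$ has an element of infinite order, it contains $A_p$. Otherwise, by Baire's theorem, the subgroup $A[p^s]$ of elements killed by $p^s$ is open for some $s$, and hence infinite. Then $A[p]$ is infinite. Being metrizable, it is isomorphic to $B_p$.

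Thus $G$ has a closed subgroup $H$ isomorphic to $A_p$ or $B_p$. Let $X$ be the $H$-compactum from Theorem 1. Then $G$ acts freely on $G\times_HX$, with orbit space $X/H$. The projection $G\to G/H$ has a continuous section [S, I.1.2]. Hence $G\times_HX$ is homeomorphic to $(G/H)\times X$, which is one-dimensional. ∎

### 5.2. Finite Sylow subgroups

Let $Y=X/G$. We may assume $n=\dim X<\infty$, and we must prove $\dim Y\le n$.

Let $\Theta$ be either $S^{n+3}$ or $K(\mathbb Z,n+3)$. For a locally compact separable metrizable $U$ with one-point compactification $U^+$, define the abelian group
$$g(U)=[U^+\wedge S^2,\Theta]_*.$$
For compact $U$ this is $\pi_2\operatorname{Map}(U,\Theta)=[U,\Omega^2\Theta]$. The following properties are standard, since $\Theta$ is $(n+2)$-connected and has the homotopy type of an ANR.

* The sequence $g(U\setminus A)\to g(U)\to g(A)$ is exact for closed $A\subset U$.
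* The functor $g$ takes inverse sequences of compacta to direct limits.
* Every element of $g(U)$ comes from a relatively compact open subset.
* The group $g(U)$ is a direct summand of $g(U^+)$.
* If $\dim U\le n$, then $g(U)=0$.

Fix a prime $p$. Call a space *good* if $g(U)\otimes\mathbb Z_{(p)}=0$ for all its locally closed subsets $U$. Choose an open normal subgroup $N\subset G$ that meets a Sylow $p$-subgroup trivially. Every finite continuous quotient of $N$ then has order prime to $p$.

**Step 1: $X/N$ is good.** Let $\Gamma$ be a finite group of order prime to $p$, and let $P$ be a finite $\Gamma$-CW complex. We claim that
$$
\pi_i\operatorname{Map}(P/\Gamma,\Theta)\otimes\mathbb Z_{(p)}\ \cong\ \big(\pi_i\operatorname{Map}(P,\Theta)\otimes\mathbb Z_{(p)}\big)^\Gamma\qquad(i\ge2),\tag{10}
$$
with the constant maps as base points. The fibre of $\operatorname{Map}(P^{(r)},\Theta)\to\operatorname{Map}(P^{(r-1)},\Theta)$ has $i$-th homotopy group $C^r(P;\pi_{i+r}\Theta)$ for $i\ge1$. The cellular cochains of $P/\Gamma$ are the invariant cochains of $P$. Taking invariants is exact on $\mathbb Z_{(p)}[\Gamma]$-modules. So (10) follows by induction over skeleta and the five lemma.

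Every $N$-compactum $B$ is an equivariant inverse limit of such complexes. Indeed, take a countable separating family of functions $B\to[0,1]$, each invariant under an open normal subgroup. Together with their translates, they embed $B$ in a product of finite-dimensional cubes whose coordinates are permuted by $N$. Then take shrinking invariant polyhedral neighbourhoods of its projections to the finite subproducts.

By (10) and continuity, $g(B/N)\otimes\mathbb Z_{(p)}\to g(B)\otimes\mathbb Z_{(p)}$ is injective. For a locally closed $U\subset X/N$, apply this to the one-point compactification $B$ of its preimage in $X$. Here $g(B)=0$ and $B/N=U^+$. Thus $X/N$ is good.

**Step 2: $Y$ is good.** By exactness, a space is good if some closed subset and its complement are good. So finite unions of good open sets are good. Since every class comes from a relatively compact open set, a locally good space is good.

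The map $X/N\to Y$ is a quotient by a finite group. The sets of points having at most $r$ preimages form a finite closed filtration of $Y$. Over the set of points with exactly $r$ preimages, the map is a covering. Each stratum is therefore locally homeomorphic to a locally closed subset of $X/N$, and so is good. Hence $Y$ is good.

**Step 3: conclusion.** Steps 1 and 2 apply to every prime. Thus $g(U)=0$ for all locally closed $U\subset Y$.

For $\Theta=K(\mathbb Z,n+3)$, this says that $H_c^{n+1}(U;\mathbb Z)=0$ for all such $U$. So $\dim_{\mathbb Z}Y\le n$.

It remains to prove that $Y$ is finite-dimensional. Call a CW complex $T$ *null* if every map from a closed subset of $Y$ to $T$ is null-homotopic. Such maps then extend over $Y$. Taking $\Theta=S^{n+3}$ shows that a CW model of $\Omega^2S^{n+3}$ is null.

If $T$ is null, so is its suspension $\Sigma T$. Indeed, let $B\subset Y$ be closed, and write a map $B\to\Sigma T$ as $x\mapsto[u(x),t(x)]$, where $u$ is defined for $0<t(x)<1$. Extend $u$ from $t^{-1}[1/3,2/3]$ to a map $u':B\to T$. Choose a continuous $\lambda:[0,1]\to[0,1]$ equal to $0$ on $[0,1/3]$ and to $1$ on $[2/3,1]$. The given map is homotopic to $[u,\lambda t]=[u',\lambda t]$, which contracts by shrinking the second coordinate to zero.

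The sphere $S^{n+3}$ is a homotopy retract of $\Sigma^2\Omega^2S^{n+3}$, so it is null. Hence $\dim Y\le n+3$. Alexandroff's theorem now gives $\dim Y=\dim_{\mathbb Z}Y\le n$. ∎

## References

[ABS] M. F. Atiyah, R. Bott, A. Shapiro, *Clifford modules*, Topology 3, Suppl. 1 (1964), 3–38.

[BRW] G. E. Bredon, F. Raymond, R. F. Williams, *p-Adic groups of transformations*, Trans. Amer. Math. Soc. 99 (1961), 488–498.

[CM] D. Clausen, A. Mathew, *Hyperdescent and étale K-theory*, Invent. Math. 225 (2021).

[D] A. N. Dranishnikov, *On a problem of P. S. Aleksandrov*, Mat. Sb. 135 (1988), 551–557.

[DW] A. N. Dranishnikov, J. E. West, *Compact group actions that raise dimension to infinity*, Topology Appl. 80 (1997), 101–114; corrected version, arXiv:math/0212329.

[DyW] J. Dydak, J. J. Walsh, *Infinite-dimensional compacta having cohomological dimension two: an application of the Sullivan conjecture*, Topology 32 (1993), 93–104.

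[HW] W. Hurewicz, H. Wallman, *Dimension Theory*, Princeton University Press, 1941.

[K] M. Karoubi, *K-Theory: An Introduction*, Springer, 1978.

[L1] M. Levin, *Resolving rational cohomological dimension via a Cantor group action*, arXiv:1309.7489.

[L2] M. Levin, *On actions of abelian Cantor groups*, arXiv:1910.00606.

[L3] M. Levin, *Resolving compacta by free p-adic actions*, Fund. Math. 255 (2021), 181–207; arXiv:1909.12648.

[L4] M. Levin, *On p-adic actions raising dimension by 2*, arXiv:1910.01476.

[O] OpenAI, *The Hilbert–Smith conjecture in every finite dimension*, preprint, September 2026.

[RW] F. Raymond, R. F. Williams, *Examples of p-adic transformation groups*, Bull. Amer. Math. Soc. 66 (1960); Ann. of Math. 78 (1963), 92–106.

[Se] G. Segal, *Equivariant K-theory*, Publ. Math. IHÉS 34 (1968), 129–151.

[S] J.-P. Serre, *Galois Cohomology*, Springer, 1997.

[Y] C. T. Yang, *p-Adic transformation groups*, Michigan Math. J. 7 (1960), 201–218.

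[Ya] Z. Yang, *A compact group action which raises dimension to infinity*, arXiv:math/0212159.

[Z] E. I. Zelmanov, *On periodic compact groups*, Israel J. Math. 77 (1992), 83–95.
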